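\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Smoothing subsets of the Hamming cube and \\ dimension reduction in $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every fixed $D>1$, each $n$-point subset of $L_1$ embeds with
distortion $D$ into $\ell_1^d$ with $d\le n^{1/D+o(1)}$. Earlier bounds were
linear in $n$ for every constant distortion. This follows from a sharp result:
subsets of $\{0,1\}^m$ of polynomial size embed with distortion $D$ in
dimension $m^{1/D+o(1)}$, and the exponent $1/D$ is optimal for every $D>1$. We
also embed every $n$-point subset of $L_1$ into $L_p$, $1<p\le2$, with
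distortion $O(1+(p-1)\log n)$, and we raise the lower bound on the dimension
for distortion $1+\e$ from $n^{1-O(1/\log(1/\e))}$ to
$n^{1-O(\e\log(1/\e))}$.
\end{abstract}

\section{The Hamming cube, distortion, and dimension}

A map between metric spaces is a $D$-embedding if, after rescaling, it expands
no distance and contracts none by a factor larger than $D$. We write
$\|\cdot\|$ for the $\ell_1$ norm and regard $\{0,1\}^m$ as a subset of
$\ell_1^m$. Brinkman and Charikar~\cite{bc} found $n$-point subsets of $L_1$
whose $D$-embeddings into $\ell_1^d$ need $d\ge n^{\Omega(1/D^2)}$. Lee and
Naor~\cite{ln} derived this from their lower bound of $\sqrt{1+(p-1)k}$ for the
$L_p$ distortion of the level $k$ diamond graph, $1<p\le 2$.

In the other direction, Newman and Rabinovich~\cite{nr} showed that dimension
$O(n/\e^2)$ suffices for distortion $1+\e$, and Andoni, Naor and Neiman
obtained dimension $O(n/D)$ for distortion $D$ (see~\cite{icm}). To our
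knowledge, no bound sublinear in $n$ was known for any constant distortion; the
possibility is raised in~\cite[Section~5.1]{bourbaki}. (For subsets of $L_p$
with fixed $1<p<\infty$, embeddings into $\ell_p^d$ with $d=n^{o(1)}$ were
recently obtained in~\cite{oai}.) Our main result determines the tradeoff
between distortion and dimension for polynomial size subsets of the cube.

\begin{theorem}\label{thm:cube}
Fix $\gamma>0$.
\begin{enumerate}
\item[(a)] Let $D>1$, $n\ge n_0(D,\gamma)$ and $m\le n$. Every
$X\subseteq\{0,1\}^m$ with $|X|\le n$ $D$-embeds into $\ell_1^d$ with
$d\le m^{1/D}n^\gamma$.
\item[(b)] There are $C=C(\gamma)$ and, for arbitrarily large $m$, sets
$X\subseteq\{0,1\}^m$ with $|X|\le m^C$ such that for all $D\ge1$, a
$D$-embedding of $X$ into $\ell_1^d$ needs $d+1\ge m^{1/D-\gamma}$.
\end{enumerate}
\end{theorem}

In the setting of (b), the diamond graph argument gives $m^{\Omega(1/D^2)}$. We
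reach the exact exponent by replacing its quadrilaterals with cubes. For (a),
we move the points slightly, by a nonlinear $(1+\e)$-Lipschitz map, so that
every difference is spread over many coordinates. A small sample of coordinates
then expands no distance by much. Part (a) extends to arbitrary subsets of
$L_1$.

\begin{corollary}\label{cor:main}
For every fixed $D>1$, each $n$-point set $X\subseteq L_1$ $D$-embeds into
$\ell_1^d$ with $d\le n^{1/D+o(1)}$.
\end{corollary}

\begin{proof}
Fix $1<D'<D$ and $0<\e<1$ with $D'(1+\e)^3/(1-\e)\le D$. By~\cite{nr} (see
also~\cite{bourbaki}), the metric of $X$ is $(1+\e)$-equivalent to a positive
combination of $m=O(n/\e^2)$ cut semimetrics. Rounding the weights, it is
$(1+\e)^2$-equivalent to a finite sum $\sum_{j}(1+\e)^j\delta_j$, where
$j\in\mathbb Z$ and each $\delta_j$ is the semimetric induced by a map
$X\to\{0,1\}^m$. Theorem~\ref{thm:cube}(a), with $\max\{m,n\}$ in place of $n$,
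gives $f_j:X\to\ell_1^{d'}$ with $d'\le n^{1/D'+o(1)}$ and
$\delta_j(x,y)\le\|f_j(x)-f_j(y)\|\le D'\delta_j(x,y)$.

Choose $J=O(\log n)$ with $D'm\sum_{i\ge1}(1+\e)^{-iJ}\le\e$, and for each
residue class $c$ modulo $J$ let $F_c=\sum_{j\in c}(1+\e)^jf_j$. If $j$ is the
largest index in $c$ with $\delta_j(x,y)\ge1$, then the smaller indices
contribute at most $\e(1+\e)^j$ both to $\|F_c(x)-F_c(y)\|$ and to
$\sum_{i\in c}(1+\e)^i\delta_i(x,y)$. The ratio of these two quantities
therefore lies between $\frac{1-\e}{1+\e}$ and $D'$. Hence $\bigoplus_cF_c$ is
a $D$-embedding into $\ell_1^{Jd'}$, and $D'$ was arbitrarily close to $D$.
\end{proof}

A cruder smoothing gives bounds which are uniform in the parameters. The first
of them shows that the $L_p$ distortion of an $n$-point subset of $L_1$ is at
most of the order of the square of the Lee--Naor bound for the diamond graph of
the same size.

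\begin{theorem}\label{thm:uniform}
Every $n$-point subset of $L_1$, $n\ge2$, embeds into $L_p$, $1<p\le2$, with
distortion $O(1+(p-1)\log n)$. For every $D\ge2$ it $D$-embeds into $\ell_1^d$
with $d=O(n^{C/D}\log^5n)$. All the constants are universal.
\end{theorem}

This is of interest for distortions below $\sqrt{\log n}$, since at that order
an embedding into $\ell_2$ exists~\cite{cnr}. For distortion $1+\e$, the best
lower bound on the dimension was $n^{1-O(1/\log(1/\e))}$, due to Andoni,
Charikar, Neiman and Nguyen~\cite{acnn} and reproved by Regev~\cite{regev}. A
subset of the diamond does better. Let $H$ denote the binary entropy function,
in bits.

\begin{theorem}\label{thm:near}
For every $n=2^{k+1}$ there is an $n$-point subset of $L_1$ such that for all
$1\le D\le 2$, a $D$-embedding of it into $\ell_1^d$ needs
$d\ge\frac14n^{1-H(1/D)}$.
\end{theorem}

Let $\alpha(D)$ be the infimum of those $\alpha$ for which all $n$-point
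subsets of $L_1$ $D$-embed into $\ell_1^{O(n^\alpha)}$. As $\e\to0$ we obtain
$$
1-O(\e\log(1/\e))\le\alpha(1+\e)\le 1-\frac{\e}{1+\e},
$$
and in general $\Omega(1/D^2)\le\alpha(D)\le1/D$. We have not closed either
gap. In particular, the sets of Theorem~\ref{thm:cube}(b) have too many points
to improve the lower bound of~\cite{bc} when it is expressed in terms of $n$.

\section{Proof of the upper bounds}

Throughout this section $X\subseteq\{0,1\}^m$ and $|X|\le n$. The letters $x,y$
denote arbitrary distinct points of $X$, and $\delta=\|x-y\|$. Logarithms are
natural unless a base is shown. For $\rho>0$ let $\pi_\rho^x$ be the
probability vector on $X$ given by
$\pi^x_\rho(z)=e^{-\|x-z\|/\rho}/Z_\rho(x)$, and set
$$
A_\rho(x)=\sum_{z\in X}\pi^x_\rho(z)\,z,\qquad
h_\rho(x)=\sum_{z\in X}\pi^x_\rho(z)\frac{\|x-z\|}{\rho}.
$$
The first lemma charges the expansion of $A_\rho$ to a growth rate which
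telescopes over the scales. This is the principle behind the random partitions
of~\cite{ckr,frt} and the partitions of unity of~\cite{ext}.

\begin{lemma}\label{lem:avg}
With $b_\rho=\min\{1,2\delta/\rho\}$ we have
\begin{enumerate}
\item[(i)] $\|A_\rho(x)-x\|\le\rho h_\rho(x)$ and
$\sum_{j\in\mathbb Z}h_{2^j\rho}(x)\le2\log n$;
\item[(ii)] $\|\pi^x_\rho-\pi^y_\rho\|\le2b_\rho$ and
$\|A_\rho(x)-A_\rho(y)\|_\infty\le b_\rho$;
\item[(iii)] $\|A_\rho(x)-A_\rho(y)\|\le(b_\rho+2h_\rho(x)+2h_\rho(y))\,\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) is the triangle inequality. By Jensen's inequality,
$Z_{2\rho}(x)/Z_\rho(x)=\sum_z\pi^x_\rho(z)e^{\|x-z\|/(2\rho)}
\ge e^{h_\rho(x)/2}$. Since $1\le Z_\rho(x)\le n$, the second bound follows.

Let $\alpha$ and $\beta$ be the positive and negative parts of
$\pi^x_\rho-\pi^y_\rho$. From $\pi^y_\rho\ge e^{-2\delta/\rho}\pi^x_\rho$ we get
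$\alpha\le b_\rho\pi^x_\rho$, and likewise $\beta\le b_\rho\pi^y_\rho$. Thus
$\alpha$ and $\beta$ have a common total mass $\tau\le b_\rho$, which gives
(ii). For (iii), take norms in
$$
A_\rho(x)-A_\rho(y)=\tau(x-y)+\sum_z\alpha(z)(z-x)-\sum_z\beta(z)(z-y).
$$
The three terms contribute at most $b_\rho\delta$, $2\delta h_\rho(x)$ and
$2\delta h_\rho(y)$.
\end{proof}

Averaging $A_\rho$ over $\Omega(\log n)$ scales gives a map with bounded
Lipschitz constant. The main step is to bring this constant down to $1+\e$. At
most scales, a net of bounded size approximates $X$ near $x$, and we may
average together coordinates which this net does not distinguish. Call a matrix
stochastic if its columns are probability vectors. Such a matrix does not
increase the $\ell_1$ norm.

\begin{lemma}\label{lem:smooth}
Let $0<\e<\frac12$, $n\ge n_0(\e)$ and $0<r\le m$. There is a map
$\Phi:X\to\mathbb R^m$ such that for all $x,y$,
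$$
\|\Phi(x)-x\|\le r,\qquad \|\Phi(x)-\Phi(y)\|_\infty\le n^\e\delta/r,
$$
and $\|\Phi(x)-\Phi(y)-Q(x-y)\|\le\e\delta$ for some stochastic matrix
$Q=Q_{x,y}$.
\end{lemma}

\begin{proof}
Let $J=\lceil\frac\e3\log_2n\rceil$. The following constants depend only on
$\e$:
$$
K=1+\frac{24}{\e},\quad \theta=\frac{\e}{100K},\quad M=\frac K\theta,\quad
q=\Big\lceil\log_2\frac{3M}{\theta}\Big\rceil,\quad s=2^{\lceil qM\rceil}.
$$
Put $r_0=\theta2^{-J}r/K$ and $\bar A=\frac1J\sum_{j=1}^JA_{2^{-j}r_0}$. By
Lemma~\ref{lem:avg}, $\bar A$ is $K$-Lipschitz and
\begin{equation}\label{eq:crude}
\|\bar A(x)-x\|\le\theta2^{-J}r,\qquad
\|\bar A(x)-\bar A(y)\|_\infty=O_\e(4^J\delta/r).
\end{equation}

From now on $\rho$ ranges over the $J$ scales $r/2,\ldots,r/2^J$. Let $B(x,t)$
denote the closed ball in $X$, and call $x$ light at scale $\rho$ if
$|B(x,3M\rho)|\le s|B(x,\theta\rho)|$. The product over $\rho$ of the ratios
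$|B(x,2^q\theta\rho)|/|B(x,\theta\rho)|$ is at most $n^q$. So each $x$ is light
at all but at most $q\log_2n/\log_2s\le\theta J$ scales.

Fix $\rho$ and $z\in X$. Let $N$ be a maximal set of points of $B(z,M\rho)$
which are light at scale $\rho$ and have mutual distances greater than
$2\theta\rho$. For $w\in N$, the balls $B(w,\theta\rho)$ are disjoint subsets
of $B(z,2M\rho)$, and each has at least $|B(w,3M\rho)|/s\ge|B(z,2M\rho)|/s$
points. Hence $|N|\le s$.

Declare coordinates $i,i'$ equivalent if $w_i=w_{i'}$ for all $w\in N$. There
are at most $2^s$ classes. Call a class small if it has fewer than
$2^{-s}\theta\rho$ elements, so that the small classes have at most
$\theta\rho$ elements in total. Let $P$ be the stochastic matrix whose $i$th
column is uniform on the class of $i$ if that class is not small, and uniform
on all $m$ coordinates otherwise. Then $\|Pw-w\|\le2\theta\rho$ for $w\in N$.
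Also $PX\subseteq[0,2]^m$, and since $\rho\le m$ the entries of $P$ are at most
$2^s/(\theta\rho)$. Define $\phi=\phi_{\rho,z}$ by
$$
\phi(x)=\bar A(x)+\tau(x)\big(Px-\bar A(x)\big),\qquad
\tau(x)=\min\Big\{1,\frac{9\theta\rho}{\|Px-\bar A(x)\|}\Big\}.
$$
Thus $\|\phi(x)-\bar A(x)\|\le9\theta\rho$ and
$\|\phi(x)-x\|\le10\theta\rho$. The radial retraction onto a ball is
$2$-Lipschitz, so $\phi$ is $(3K+2)$-Lipschitz. Moreover,
\begin{align*}
\phi(x)-\phi(y)={}&(1-\tau(x))\big(\bar A(x)-\bar A(y)\big)+\tau(x)P(x-y)\\
&+(\tau(x)-\tau(y))\big(Py-\bar A(y)\big).
\end{align*}
Here $|\tau(x)-\tau(y)|\le(K+1)\delta/(9\theta\rho)$ and
$\|Py-\bar A(y)\|_\infty\le2$. With~\eqref{eq:crude} and the bound on the
entries of $P$, this gives $\|\phi(x)-\phi(y)\|_\infty=O_\e(4^J\delta/r)$.

Now let $\Phi(x)=\frac1J\sum_\rho\sum_z\pi^x_\rho(z)\phi_{\rho,z}(x)$, so that
$\|\Phi(x)-x\|\le r$. Fix $x,y$, choose $\rho$ uniformly at random, and then
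choose $z$ according to $\pi^x_\rho$. We have
\begin{align*}
\Phi(x)-\Phi(y)={}&\E\big[\phi_{\rho,z}(x)-\phi_{\rho,z}(y)\big]\\
&+\frac1J\sum_{\rho,z}\big(\pi^x_\rho(z)-\pi^y_\rho(z)\big)
\big(\phi_{\rho,z}(y)-\bar A(y)\big).
\end{align*}
By Lemma~\ref{lem:avg}(ii), the second term has $\ell_1$ norm at most
$36\theta\delta$ and $\ell_\infty$ norm at most $8\cdot2^J\delta/r$. Since
$4^J\le4n^{2\e/3}$, the asserted $\ell_\infty$ bound follows for large $n$. For
the first term there are three cases.
\begin{enumerate}
\item If $\rho\le\delta$, then $\phi(x)-\phi(y)$ is within $20\theta\delta$ of
$x-y$.
\item Suppose that $\theta\rho\ge\delta$, that $x$ is light at scale $\rho$,
and that $\|x-z\|\le M\rho$. By maximality, some $w\in N$ is within
$2\theta\rho$ of $x$, hence within $3\theta\rho$ of $y$. For $v\in\{x,y\}$ we
get $\|Pv-v\|\le2\|v-w\|+\|Pw-w\|\le8\theta\rho$, so $\tau(v)=1$
by~\eqref{eq:crude}. Thus $\phi(x)-\phi(y)=P(x-y)$.
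\item Otherwise, we use only that $\phi(x)-\phi(y)$ is within $(3K+3)\delta$ of
$x-y$.
\end{enumerate}
The third case has probability at most $3\theta$. Indeed,
$\delta<\rho<\delta/\theta$ has probability at most
$(1+\log_2(1/\theta))/J\le\theta$ for large $n$; the point $x$ fails to be
light with probability at most $\theta$; and by Markov's inequality and
Lemma~\ref{lem:avg}(i), $\|x-z\|>M\rho$ has probability at most
$2\log n/(JM)\le\theta$. Let $Q$ be the expectation of the matrix which equals
$P$ in the second case and the identity in the other two. The total error is at
most $(36+20+9K+9)\theta\delta\le\e\delta$.
\end{proof}

\begin{lemma}\label{lem:sample}
Let $0<\e<\frac12$, $n\ge n_1(\e)$ and $0<r\le m$. There is a map
$f:X\to\ell_1^d$ with $d\le n^{2\e}m/r$ such that for all $x,y$,
$$
(1-\e)\delta-2r\le\|f(x)-f(y)\|\le(1+2\e)\delta,
$$
and $\|f(x)-f(y)\|\ge1-2\e$ whenever $\delta=1$.
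\end{lemma}

\begin{proof}
Let $v=\Phi(x)-\Phi(y)$. By Lemma~\ref{lem:smooth},
$\delta-2r\le\|v\|\le(1+\e)\delta$. If $\delta=1$ then $\|Q(x-y)\|=1$, so
$\|v\|\ge1-\e$. Let $f$ consist of $d=\lfloor n^{2\e}m/r\rfloor$ independent,
uniformly chosen coordinates of $\Phi$, multiplied by $m/d$. Then
$\|f(x)-f(y)\|$ is an average of $d$ independent variables with mean $\|v\|$,
values in $[0,R\delta]$ and variance at most $2R\delta^2$, where $R=n^\e m/r$.
By Bernstein's inequality, it differs from $\|v\|$ by more than $\e\delta$ with
probability at most $2e^{-d\e^2/(5R)}<n^{-2}$. Take a union bound over the
pairs.
\end{proof}

We now choose a random window containing a fraction of about $1/D$ of the
scales, and preserve the distances in that window. The last assertion of
Lemma~\ref{lem:sample} allows the window to wrap around from the largest scales
to the smallest. The use of parities to discard large scales goes back
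to~\cite{kor}.

\begin{proof}[Proof of Theorem~\ref{thm:cube}(a)]
Choose $0<\e\le\gamma/11$ with $\lambda=1/D+8\e<1$. If $m\le n^\e$ there is
nothing to prove. Otherwise pad with zeros to length $2^k\le2m$, note that
$k\to\infty$ with $n$, and let $l=\lceil\lambda k\rceil$. Choose
$a\in\{0,\ldots,k-1\}$ uniformly and define a random map $g$ on $X$ as follows.

If $a+l\le k$, throw the coordinates independently and uniformly into $2^{a+l}$
bins, and replace each point by its vector of parities over the bins. Then
apply Lemma~\ref{lem:sample} to the image, with $r=2^a$. Taking parities
expands no distance. Each of the $\delta$ coordinates where $x$ and $y$ differ
shares a bin with another of them with probability at most $\delta/2^{a+l}$.
Hence
\begin{equation}\label{eq:served}
\E\big[\|g(x)-g(y)\|\,\big|\,a\big]\ge(1-4\e)\delta
\end{equation}
provided that $2^a/\e\le\delta\le\e2^{a+l}$.

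If $a+l>k$, split the coordinates uniformly at random into $t=2^{a+l-k}$ blocks
of equal size. Apply Lemma~\ref{lem:sample} to the projection of $X$ on each
block, with $r=2^{k-l}\le2^k/t$, and let $g$ be the direct sum. Summing over
the blocks gives $\|g(x)-g(y)\|\ge(1-\e)\delta-2^{a+1}$, so~\eqref{eq:served}
holds if $\delta\ge2^a/\e$. It also holds if $\delta\le\e t$, because then the
expected number of blocks in which $x$ and $y$ differ exactly once is at least
$(1-\e)\delta$.

In both cases $g$ is $(1+2\e)$-Lipschitz and has at most $n^{2\e}2^l$
coordinates. Suppose that an integer $a'\equiv a\pmod k$ satisfies
$2^{a'}/\e\le\delta\le\e2^{a'+l}$. As $1\le\delta\le2^k$, we have $-l<a'<k$. So
either $a'=a$, or $a'=a-k$ and $a+l>k$, and in either event~\eqref{eq:served}
holds. There are at least $l-2\log_2(1/\e)-1\ge(\lambda-\e)k$ integers $a'$
satisfying these two inequalities, and they are distinct modulo $k$. Therefore
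$\E\|g(x)-g(y)\|\ge(\lambda-5\e)\delta$.

By Hoeffding's inequality and a union bound, the direct sum of
$O(\e^{-2}\log n)$ independent copies of $g$ has, with positive probability,
distortion at most $(1+2\e)/(\lambda-6\e)\le D$. Since
$2^l\le4m^{1/D}n^{8\e}$, its dimension is at most $m^{1/D}n^{11\e}$ for large
$n$.
\end{proof}

For the uniform bounds we smooth with Lemma~\ref{lem:avg} alone. The random
sum below is a discrete form of Indyk's Cauchy projection~\cite{indyk}, in
which each coordinate is smoothed at a scale proportional to its coefficient.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Approximating the weights of cuts by rationals, we may assume that the set $X$
lies in some cube $\{0,1\}^m$. Write $v_j=A_{2^j}(x)-A_{2^j}(y)$,
$b_j=\min\{1,2^{1-j}\delta\}$ and $g_j=h_{2^j}(x)+h_{2^j}(y)$. By
Lemma~\ref{lem:avg},
\begin{equation}\label{eq:vj}
\|v_j\|_\infty\le b_j,\qquad\|v_j\|\le(b_j+2g_j)\delta,\qquad
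\sum_{j\in\mathbb Z}g_j\le4\log n.
\end{equation}
Call $j$ fine if $2^j\le\delta/(16\log n)$. For such $j$ we have
$\|v_j-(x-y)\|\le2^jg_j\le\delta/4$, so at least $\delta/2$ coordinates of
$v_j$ have absolute value at least $1/2$.

Let $\sigma=p-1$, fix $x_0\in X$, and define $f:X\to\ell_p$ by
$f(x)=\bigoplus_{j\in\mathbb Z}2^{j\sigma/p}(A_{2^j}(x)-A_{2^j}(x_0))$.
By~\eqref{eq:vj},
$$
\|f(x)-f(y)\|_p^p\le\sum_j\min\{2^j,2\delta\}^\sigma(b_j+2g_j)\delta
=O\big(\delta^p(1/\sigma+\log n)\big),
$$
while the fine indices alone contribute at least
$\frac\delta8\sum_{j\text{ fine}}2^{j\sigma}
=\Omega(\delta^p/(\sigma\log^\sigma n))$. Since
$\log^\sigma n=\sigma^{-\sigma}(\sigma\log n)^\sigma
\le2(1+\sigma\log n)^\sigma$, the distortion is $O(1+\sigma\log n)$.

For the second assertion, let $J$ be an integer with
$2\log_2(32\log n)\le J\le\log_2n$, and put $t_j=2^{j+J}$. For $j\ge-J$ and
$1\le i\le m$, let $\xi_{ji}$ be independent symmetric variables, equal to
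$\pm t_j$ with total probability $1/t_j$ and to $0$ otherwise. Almost surely
only finitely many are nonzero. Set
$F(x)=\sum_{j,i}\xi_{ji}A_{2^j}(x)_i$ and
$Y=F(x)-F(y)=\sum_{j,i}\xi_{ji}v_{ji}$.

The sum of the terms of $Y$ with a given $j$ has variance at most
$t_jb_j\|v_j\|$ and expected absolute value at most $\|v_j\|$.
By~\eqref{eq:vj}, the terms with $t_j\le\delta$ have total variance at most
$(2+8\log n)\delta^2$, and
$\sum_{t_j>\delta}\|v_j\|\le(J+3+8\log n)\delta$. Hence
$\E|Y|=O(\delta\log n)$. Every term is bounded by $t_jb_j\le2^{J+1}\delta$, and
the same estimates give $\E Y^2=O(2^J\delta^2\log n)=O(4^J\delta^2)$. Using
$\cosh u\le1+u^2$ for $|u|\le2$, we conclude that
$\E\exp(|Y|/(2^J\delta))=O(1)$.

Let $Y^*=\max_{j,i}|\xi_{ji}v_{ji}|$. By symmetry and convexity,
$\E|Y|\ge\E Y^*$. At least $J-\log_2(32\log n)\ge J/2$ fine indices $j$ have
$t_j\ge\delta$, and for each of them
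$\Pr[Y^*\ge t_j/2]\ge1-e^{-\delta/(2t_j)}\ge\delta/(4t_j)$. Integrating the
tail of $Y^*$ over the intervals $[t_j/4,t_j/2]$ gives $\E|Y|\ge J\delta/32$.

By Bernstein's inequality for subexponential variables, the average of
$d=O(4^J\log n)$ independent copies of $|Y|$ is within $\delta/64$ of its mean
with probability at least $1-n^{-2}$. So, with positive probability, $d$
independent copies of $F$ embed $X$ into $\ell_1^d$ with distortion at most
$C_0(\log n)/J$, for a universal $C_0$. Take
$J=\lceil\max\{C_0(\log n)/D,\,2\log_2(32\log n)\}\rceil$. If this exceeds
$\log_2n$, use instead the $2$-embedding of~\cite{nr}, whose dimension is
$O(n)=O(4^J)$.
\end{proof}

\section{Proof of the lower bounds}

As in Regev's argument~\cite{regev}, we read the image of an edge as a
probability distribution on the coordinates and apply the chain rule for mutual
information. The information gained at one level is controlled by the following
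form of Pisier's inequality, proved by the method of Ivanisvili, van Handel and
Volberg~\cite{ivv}. It is important that the first term on the right loses no
constant factor.

Let $\mu_q$ be the product measure on $\{0,1\}^k$ whose coordinates have mean
$q$. Write $\partial_iF(u)=F(u^{i\to1})-F(u^{i\to0})$, where $u^{i\to c}$ is
$u$ with its $i$th coordinate set to $c$.

\begin{lemma}\label{lem:pisier}
Let $F:\{0,1\}^k\to\mathbb R$ and $\partial_iF=b_i+g_i$, where $b_i$ and $g_i$
do not depend on the $i$th coordinate. If $x,y$ are independent with law
$\mu_q$, then
$$
\E|F(x)-F(y)|\le2q(1-q)\sum_i\E|b_i(x)|+2\Big(\sum_i\E g_i(x)^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Take independent uniform times $\tau_i\in[0,1]$. Let $u(t)_i=y_i$ if
$\tau_i<t$ and $u(t)_i=x_i$ otherwise, so that $u(t)$ has law $\mu_q$. Then
$F(y)-F(x)=\sum_i(y_i-x_i)\partial_iF(u(\tau_i))$. Let $\sigma$ be the sign of
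$F(y)-F(x)$. Since $\partial_iF(u(t))$ does not depend on $\tau_i$,
$$
\E|F(x)-F(y)|=\int_0^1\sum_i\E\big[\sigma\,(y_i-x_i)\,(b_i+g_i)(u(t))\big]\,dt.
$$
As $b_i(u(t))$ is independent of $(x_i,y_i)$, it contributes at most
$2q(1-q)\E|b_i(x)|$.

Fix $0<t<1$. Let $w_i=\frac1{2t}$ if $\tau_i<t$ and $w_i=\frac1{2(1-t)}$
otherwise. As $w_i$ is a function of $\tau_i$ with mean $1$, we may replace
$y_i-x_i$ by $\zeta_i=w_i(y_i-x_i)$ in the term containing $g_i$. Given
$u(t)=u$, the $\zeta_i$ are independent, with mean
$\frac12(u_i-q)+\frac12(q-u_i)=0$ and second moment at most
$\frac1{4t}+\frac1{4(1-t)}=\frac1{4t(1-t)}$. Hence
$$
\E\Big|\sum_i\zeta_ig_i(u(t))\Big|\le\frac1{2\sqrt{t(1-t)}}
\Big(\sum_i\E g_i(x)^2\Big)^{1/2},
$$
and the first factor on the right has integral $\pi/2\le2$.
\end{proof}

For a pair $e=(a,b)$ write $\nabla_ef=(f(b)-f(a))/\|b-a\|$. By a random edge of
$\{0,1\}^k$ we mean $e=(u^{i\to0},u^{i\to1})$, where $q\in[0,1]$ and
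$i\in\{1,\ldots,k\}$ are independent and uniform, and $u$ is drawn from
$\mu_q$. Integrating $\frac{d}{dq}\E_{\mu_q}f=\sum_i\E_{\mu_q}\partial_if$
gives
\begin{equation}\label{eq:mart}
\E\nabla_ef=\nabla_{(\mathbf 0,\mathbf 1)}f.
\end{equation}

\begin{lemma}\label{lem:info}
Let $f:\{0,1\}^k\to\ell_1^d$ satisfy $\|f(x)-f(y)\|\ge\|x-y\|/D$ for all $x,y$,
where $D\ge1$. Let $e$ be a random edge, and let $Z\in\{0,\ldots,d\}$ be a
random variable with $\Pr[Z=z\mid e]\ge|\nabla_ef_z|$ for $1\le z\le d$. If
$0<\eta<\frac14$ and $\eta^4k\ge1$, then
$$
I(e;Z)\ge(1/D-5\eta)\log(\eta^4k)-1.
$$
\end{lemma}

\begin{proof}
Put $T=\eta^4k$, $P_z(e)=\Pr[Z=z\mid e]$ and $P_z=\Pr[Z=z]$. Call $(e,z)$ heavy
if $P_z(e)>TP_z$. Let $\E_q$ denote expectation over $e$ given $q$, and set
$\theta_q=\sum_z\E_q[P_z(e)\mathbf 1_{(e,z)\text{ heavy}}]$. Apply
Lemma~\ref{lem:pisier} to each coordinate $f_z$, where $b_i$ is the part of
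$\partial_if_z$ on the heavy edges and $g_i$ is the rest. Summing over $z$ and
using Cauchy--Schwarz,
\begin{align*}
\frac{2q(1-q)k}{D}&\le2q(1-q)k\,\theta_q+2\sum_z\big(kTP_z\,\E_qP_z(e)\big)^{1/2}\\
&\le2q(1-q)k\,\theta_q+2\eta^2k.
\end{align*}
For $q\in[2\eta,1-2\eta]$ we have $q(1-q)\ge\eta$, so $\theta_q\ge1/D-\eta$.
Thus $(e,Z)$ is heavy with probability $\int_0^1\theta_q\,dq\ge1/D-5\eta$.
Finally, $I(e;Z)=\E\log(P_Z(e)/P_Z)$. The logarithm exceeds $\log T$ on heavy
pairs, and its negative part has expectation at most $1$ because
$t\log(1/t)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}(b)]
We may assume $\gamma<1$. Let $\eta=\gamma/6$, fix $k\ge3$ with
$\eta\log k\ge1+4\log(1/\eta)$, and let $m=k^j$. We define edges of levels
$0,\ldots,j$ in $\{0,1\}^m$. An edge of level $l$ is a pair $(a,b)$ in which
$b-a$ is the indicator of an interval of $k^{j-l}$ coordinates, and the only
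edge of level $0$ is $(\mathbf 0,\mathbf 1)$. Given an edge of level $l<j$,
split its interval into $k$ equal subintervals. Adding to $a$ the indicators of
all unions of these gives a rescaled copy of $\{0,1\}^k$, whose $k2^{k-1}$
edges are declared to have level $l+1$. Let $X$ be the set of all endpoints.
Each of them is an endpoint of an edge of level $j$, so
$|X|\le2(k2^{k-1})^j\le m^k$.

Let $f:X\to\ell_1^d$ satisfy $\|x-y\|/D\le\|f(x)-f(y)\|\le\|x-y\|$. Put
$e_0=(\mathbf 0,\mathbf 1)$, and let $e_l$ be a random edge of the cube built
on $e_{l-1}$. By~\eqref{eq:mart}, $\nabla_{e_l}f$ is a martingale. Given
$e_1,\ldots,e_j$, let $Z=z$ with probability $|\nabla_{e_j}f_z|$ for
$1\le z\le d$, and let $Z=0$ with the remaining probability. By convexity,
$\Pr[Z=z\mid e_1,\ldots,e_l]\ge|\nabla_{e_l}f_z|$. So, after rescaling,
Lemma~\ref{lem:info} applies to $e_l$ conditionally on $e_1,\ldots,e_{l-1}$. By
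the choice of $k$,
$$
\log(d+1)\ge\sum_{l=1}^jI(e_l;Z\mid e_1,\ldots,e_{l-1})\ge j(1/D-6\eta)\log k,
$$
and the right side equals $(1/D-\gamma)\log m$.
\end{proof}

For the last theorem we subdivide only one of the two paths of each
quadrilateral in the diamond. When $D<2$ this already forces that path to bend,
and the number of points now doubles at each level instead of quadrupling.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
In $L_1[0,1]$, take the points $x_t=\mathbf 1_{[0,t]}$ for
$t\in2^{-k}\mathbb Z\cap[0,1]$. For each dyadic interval $I=[s,t]$ with
$|I|>2^{-k}$ and midpoint $c$, add the point $y_I=\mathbf 1_{[0,s]\cup[c,t]}$.
There are $2^{k+1}$ points in all. The point $y_I$ is at distance $|I|$ from
$x_c$, and at distance $|I|/2$ from $x_s$ and from $x_t$.

Let $f$ be a $D$-embedding into $\ell_1^d$, normalized as in the previous
proof, and write $M_I=\nabla_{(x_s,x_t)}f$ for every dyadic $I=[s,t]$ with
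$|I|\ge2^{-k}$. Then $\|M_I\|\le1$. If $I_0,I_1$ are the halves of $I$, then
$M_I=\frac12(M_{I_0}+M_{I_1})$ and
\begin{align*}
\tfrac{|I|}{2}\|M_{I_0}-M_{I_1}\|&=\|2f(x_c)-f(x_s)-f(x_t)\|\\
&\ge2\|f(x_c)-f(y_I)\|-|I|\ge(2/D-1)|I|.
\end{align*}
Choose a dyadic interval $I^*$ of length $2^{-k}$ by $k$ independent fair bits.
Let $Z$ be a random one of the $2d$ extreme points of the unit ball of
$\ell_1^d$, with $\E[Z\mid I^*]=M_{I^*}$. Then
$\E[Z\mid I^*\subseteq I]=M_I$, so the laws of $Z$ given $I^*\subseteq I_0$ and
given $I^*\subseteq I_1$ are at total variation distance at least $2/D-1$.
Hence each bit can be guessed from $Z$ and the preceding bits with probability
at least $1/D\ge1/2$. Fano's inequality and the chain rule give
$\log_2(2d)\ge k(1-H(1/D))$, which implies the stated bound.
\end{proof}

\end{document}
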